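\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\HH}{\mathrm{H}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\fr}{\mathfrak{r}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\Adele}{\mathbf{A}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
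\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Poisson summation on $BG$ and the constant in Malle's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loughran and Santens have conjectured a formula for the leading constant in Malle's conjecture, in terms of the Brauer group of the stack $BG$. We obtain their constant from a non-abelian summation formula. When fields are ordered by the product of the ramified primes, we deduce that their exact constant is a lower bound for all nilpotent groups and, in the sense of the upper limit, for all metabelian groups, over every number field. In particular the transcendental Brauer group cannot be left out of the formula.
\end{abstract}

\maketitle
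\tableofcontents

\section{Introduction}

\subsection{Malle's conjecture}
Let $k$ be a number field and $G$ a non-trivial finite group. Malle \cite{Mal} predicted the order of growth of the number of $G$-extensions of $k$, but not the leading constant. A constant was proposed by Loughran and Santens \cite{LS,LS26}. For a height $H$ on $BG$ and a thin set $\Omega\subseteq BG[k]$, put
\[N(H,\Omega,B)=\frac1{|G|}\#\{\varphi\in\Hom(\Gamma_k,G):\varphi\notin\Omega,\ H(\varphi)\le B\}.\]
Let $\cC$ be the set of conjugacy classes of minimal weight, $1/a$ their weight and $b$ the number of their Galois orbits. If $\cC$ generates $G$, then \cite[Conj.~9.1]{LS} asserts that $N(H,\Omega,B)\sim c(k,G,H)B^a(\log B)^{b-1}$ for suitable $\Omega$, where
\begin{equation}\label{eq:LS}
c(k,G,H)=\frac{a^{b-1}\,|\Br_{\cC}BG/\Br k|\;\tau_H(BG(\Adele_k)_{\cC}^{\Br})}{|\wh G(k)|\,(b-1)!}.
\end{equation}
Here $\Br_\cC BG$ is the partially unramified Brauer group and $\tau_H$ is the Tamagawa measure. The basic case is that of an \emph{anticanonical} height, such as the norm of the product of the ramified primes. Then $a=1$ and $\cC$ consists of all non-identity classes.

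Over $\mathbb F_q(t)$ with $q$ large, Santens \cite{San} has proved a version of the conjecture, building on Landesman and Levy \cite{LL}. Over number fields the evidence for \eqref{eq:LS} comes mainly from abelian groups \cite{Wri,Woo,Tav} and from small groups, as in \cite[\S10]{LS} and \cite{ST,SV}. Koymans and Pagano \cite{KP,KP2} have asymptotic formulae for certain nilpotent groups. Alberts and Bucur \cite{AB} treat all groups of class two under a Lindel\"of-type hypothesis, without determining $b$ or the constant. For $A_4$, Loughran and Paterson \cite{LP} prove a lower bound of the right order of magnitude.

\subsection{Main results}
We consider \emph{abelian-by-nilpotent} groups, meaning that the last term $A$ of the lower central series of $G$ is abelian. All nilpotent groups and all metabelian groups are of this kind.

\subsubsection{The constant is a lower bound}

\begin{theorem}\label{thm:main}
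Let $G$ be abelian-by-nilpotent, $H$ an anticanonical height and $\Omega$ any thin set. Then at least one of the following holds.
\begin{enumerate}
\item $\displaystyle\liminf_{B\to\infty}\frac{N(H,\Omega,B)}{B(\log B)^{b-1}}\ge c(k,G,H)$.
\item There is $\theta>1$ such that $N(H,\Omega,B)\ge B^\theta$ for arbitrarily large $B$.
\end{enumerate}
Hence, unconditionally,
\[\limsup_{B\to\infty}\frac{N(H,\Omega,B)}{B(\log B)^{b-1}}\ge c(k,G,H),\qquad
\liminf_{s\to1^+}\frac{(s-1)^b}{(b-1)!\,|G|}\sum_{\varphi\notin\Omega}\frac1{H(\varphi)^{s}}\ge c(k,G,H).\]
\end{theorem}

Alternative (2) would contradict even the weak form of Malle's conjecture.

\subsubsection{Local conditions and other heights}
Call $H$ \emph{filling} if $\cC$ is stable under invertible powers, so that it may be viewed as a subset of $G$, and if
\begin{itemize}
\item $\cC\cap A$ generates $A$, and
\item there are normal subgroups $G=K_0\supset\dots\supset K_m=A$ of $G$, each of prime index in the previous one, such that every $K_{i-1}\setminus K_i$ meets $\cC$.
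\end{itemize}
Anticanonical heights are filling. So are some discriminants (see \S\ref{sec:examples}).

\begin{theorem}\label{thm:local}
Let $G$ be abelian-by-nilpotent and $H$ filling. Assume one of the following.
\begin{enumerate}
\item[(a)] $G$ is nilpotent.
\item[(b)] Every chief factor of $G$ inside $A$ has order $3$.
\item[(c)] $N(H_0,\Omega_0,B)\le B^{1+o(1)}$ for some anticanonical $H_0$ and some thin $\Omega_0$.
\end{enumerate}
Then for every thin $\Omega$ and every open $W\subseteq BG[\Adele_k]_\cC$ we have
\[\liminf_{B\to\infty}\frac{\#\{\varphi\notin\Omega:\varphi\in W,\ H(\varphi)\le B\}}{|G|\,B^a(\log B)^{b-1}}\ge c(k,G,H)\,\frac{\tau_H(W\cap BG(\Adele_k)_\cC^{\Br})}{\tau_H(BG(\Adele_k)_\cC^{\Br})}.\]
\end{theorem}

Peyre's constant for Fano varieties involves only the algebraic Brauer group. The use of the whole Brauer group in \eqref{eq:LS} was supported in \cite{LS} by heuristics and numerical data.

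\begin{corollary}\label{cor:trans}
If $\Br_\cC BG$ is replaced by its algebraic part in \eqref{eq:LS}, then the conjecture is false, already over $\Q$.
\end{corollary}

For the groups considered here, the conjectures of \cite{LS} on an anticanonical height now reduce to a single upper bound.

\begin{corollary}\label{cor:equi}
In the setting of Theorem \ref{thm:main}, suppose that
$N(H,\Omega,B)\le(c(k,G,H)+o(1))B(\log B)^{b-1}$. Then the asymptotic formula and the equidistribution conjectures \cite[Conj.~9.1, 9.10, 9.15]{LS} hold for $(G,H)$.
\end{corollary}

\subsubsection{The summation formula}
These results come from Theorem \ref{thm:sum}, an asymptotic formula for what we call \emph{free} extensions. Roughly speaking, these have a large ramified prime of each of finitely many local types, and the relevant class group torsion is small. The word is borrowed from Peyre \cite{Pey}, but the notion is different. The formula expresses the number of free extensions as a sum over the Brauer group of $BG$, with a saving of any power of the logarithm.

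We remove the layers of $G$ one at a time by Poisson summation, following the use of harmonic analysis for abelian groups in \cite{FLN,AO}. After the first layer the sums are twisted by classes of degree three, much like Kim's arithmetic Chern--Simons invariants \cite{Kim}. We index these twists by relative Brauer groups. At each layer, summing over a ramified prime cancels the Brauer classes of a fibre which do not come from the relative Brauer group. The use of one prime for each central layer goes back to Scholz and Reichardt \cite[Ch.~2]{Ser}. The comparison of Brauer groups is a quantitative relative of Harari's fibration method \cite{Har}. The qualitative Grunwald problem was solved for supersolvable groups by Harpaz and Wittenberg \cite{HW}; for solvable groups see Demeio \cite{Dem}.

The layer $A$ requires bounds for class group torsion which are unknown in general. We show that if they fail, then there are far more $G$-extensions than predicted. Links of this kind between field counting and torsion appear in \cite{KW,ALOWW}.

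\begin{remark}
This is one half of the conjecture. We do not prove the matching upper bound, which amounts to showing that extensions which are not free are negligible. For dihedral groups that would imply unproven bounds for average torsion in class groups (see \S\ref{sec:dihedral}).
\end{remark}

\subsection{Structure of the paper}
Relative Brauer groups are introduced in \S\ref{sec:rel}, and the analytic tools in \S\ref{sec:tools}. We prove the summation formula in \S\ref{sec:sum}, under a hypothesis on torsion which is studied in \S\ref{sec:torsion}. The main results are deduced in \S\ref{sec:constant}, and \S\ref{sec:examples} contains examples.

\subsection{Notation and conventions}
We follow \cite{LS} for heights, thin sets and Tamagawa measures, and cite the version of December 2024. We write $\Gamma_\Sigma$ for the Galois group of the maximal extension of $k$ unramified outside $\Sigma$. For each place $v$ we fix a decomposition group $\Gamma_v\subseteq\Gamma_k$, with inertia group $I_v$. The norm of an ideal is $|\fn|$, that of a finite place is $q_v$, and $e(x)=\exp(2\pi ix)$.

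Let $\mu$ be the group of roots of unity of order dividing a power of $|G|$, written additively, and put $\wh K=\Hom(K,\mu)$. Cochains are continuous and normalised, with values in $\mu$ unless stated otherwise. If $M$ is a $\Lambda$-module, then $\pr:M\rtimes\Lambda\to M$ is the tautological $1$-cocycle.

Implied constants may depend on $k$, $G$ and the fixed auxiliary choices. We often use that $O(1)^{|\Sigma|}=X^{o(1)}$ when the product of the norms of the finite places in $\Sigma$ is $O(X)$. If $Q$ is nilpotent, then $|\Hom(\Gamma_\Sigma,Q)|\le O(1)^{|\Sigma|}$, by induction along a central series.

\section{Relative Brauer groups}\label{sec:rel}

\subsection{Large sets of places}
Call a finite set of places $\Sigma$ \emph{large} if it contains the places dividing $|G|\infty$, if $\Pic\mathcal O_\Sigma=0$, and if $\HH^1(\Gamma_\Sigma,\mu_\ell)\to\prod_{v\in\Sigma}\HH^1(k_v,\mu_\ell)$ is injective for each prime $\ell$ dividing $|G|$.

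\begin{lemma}\label{lem:large}
Large sets exist, and finite sets containing them are large. If $\Sigma$ is large, then:
\begin{enumerate}
\item $\HH^3(\Gamma_\Sigma,\mu)=0$, and $\sum_{v\in\Sigma}\inv_v$ vanishes on $\HH^2(\Gamma_\Sigma,\mu)$.
\item For $M=\mu_\ell$ or $\Z/\ell\Z$, the map $\HH^2(\Gamma_\Sigma,M)\to\prod_{v\in\Sigma}\HH^2(k_v,M)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_0$ satisfy the first two conditions, and let $\Sigma\supseteq S_0$. A class in $\HH^1(\Gamma_\Sigma,\mu_\ell)$ which is trivial on $\Sigma$ lies in the finite group $\HH^1(\Gamma_{S_0},\mu_\ell)$. Each non-zero element of this group is non-zero at some place, by Chebotarev. This gives the first sentence.

By Poitou--Tate \cite[8.6.10]{NSW}, $\HH^3(\Gamma_\Sigma,\mu)$ is a sum of copies of $\HH^3(\mathbb R,\mu)\cong\mu/2\mu=0$. The rest of (1) is the reciprocity law. The kernels in (2) are dual to the corresponding kernels for $\HH^1(\Gamma_\Sigma,\wh M)$ by \cite[8.6.7]{NSW}, and these vanish because $\Sigma$ is large.
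\end{proof}

\subsection{Specialisation}
Let $P\to P'$ be a surjection of profinite groups whose kernel $K$ has order dividing $|G|$, and let $P'$ act on $\mu$. We write $\HH^j(P/P')$ for the cohomology of $C^\bullet(P)/C^\bullet(P')$. Thus a class in $\HH^2(P/P')$ is given by a $2$-cochain on $P$ whose coboundary is inflated from $P'$. This group serves as the relative Brauer group of $BP\to BP'$.

Let $\cK$ be the cone of $\mu\to R\Gamma(K,\mu)$ in the derived category of $P'$-modules. Its cohomology is $\HH^j(K,\mu)$ in degrees $j\ge1$ and zero otherwise, and $\HH^j(P/P')=\HH^j(P',\cK)$. Therefore $\HH^0(P/P')=0$ and $\HH^1(P/P')=\wh K^{P'}$, and there is an exact sequence
\begin{equation}\label{eq:HS}
0\to\HH^1(P',\wh K)\to\HH^2(P/P')\to\HH^2(K,\mu).
\end{equation}
If $K$ is abelian and $P=K\rtimes P'$, the first map is $x\mapsto x\cup\pr$ up to sign.

\begin{lemma}\label{lem:descent}
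Let $\Lambda\to P'$ be a surjection of profinite groups with kernel $\Lambda_1$, and put $\wt P=\Lambda\times_{P'}P$, which contains $\Lambda_1\times K$. Then $\HH^1(P/P')=\HH^1(\wt P/\Lambda)$, and $\HH^2(P/P')\to\HH^2(\wt P/\Lambda)$ is injective. A class $\gamma$ lies in its image if and only if the commutator pairing
\[\Lambda_1\times K\to\mu,\qquad(\sigma,g)\mapsto\gamma(\sigma,g)-\gamma(g,\sigma)\]
is trivial.
\end{lemma}
\begin{proof}
We have $\HH^j(\wt P/\Lambda)=\HH^j(\Lambda,\cK)$. As $\Lambda_1$ acts trivially on $\cK$, the cone of $\cK\to R\Gamma(\Lambda_1,\cK)$ has no cohomology in degrees at most $1$, and has $\Hom(\Lambda_1,\wh K)$ in degree $2$. Applying $R\Gamma(P',-)$ gives the first claim and an exact sequence
\[0\to\HH^2(P/P')\to\HH^2(\wt P/\Lambda)\to\Hom(\Lambda_1,\wh K)^{P'}.\]
The last map can be computed after restricting to the trivial subgroup of $P'$. So its kernel consists of the classes whose restriction to $\Lambda_1\times K$ comes from $K$, modulo cochains on $\Lambda_1$. These are the classes with trivial commutator pairing.
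\end{proof}

\subsection{Two local computations}

\begin{lemma}\label{lem:twist}
Let $Z=\langle g\rangle\subseteq G$, and suppose that $Z_0=\langle g^\ell\rangle$ has prime index $\ell$ in $Z$. Let $\gamma$ be a $2$-cochain on $Z$ with values in $\mu_n\subset\mu$. Suppose that $d\gamma$ is inflated from a cocycle $\omega$ with non-zero class in $\HH^3(Z/Z_0,\mu)$. Let $v\nmid|G|\infty$ be such that $\mu_{n|G|}\subseteq k_v$, and let $\xi:\Gamma_v\to Z$ satisfy $\xi(I_v)=Z$. Then
\[u\mapsto\inv_v\big((\xi u)^*\gamma-\xi^*\gamma\big)\]
is a non-zero homomorphism on the group of unramified homomorphisms $u:\Gamma_v\to Z_0$.
\end{lemma}
\begin{proof}
The cycle $\sum_{j=0}^{\ell-1}[g|g^j|g]$ generates $\HH_3(Z/Z_0,\Z)$. Hence
\[\lambda:=\gamma(g,g^\ell)-\gamma(g^\ell,g)=\sum_{j=0}^{\ell-1}d\gamma(g,g^j,g)\ne0.\]
The cochain in the statement is the pull-back by $(\xi,u)$ of the cocycle
\[c((y,z),(y',z'))=\gamma(yz,y'z')-\gamma(y,y')\]
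on $Z\times Z_0$. The commutator pairing of $c$ takes the value $\lambda$ on the generators $(g,1)$ and $(1,g^\ell)$. As $\mu$ is divisible, $c$ differs by a coboundary $df$ from the cocycle $\langle y,z'\rangle$, where $\langle\,,\rangle:Z\times Z_0\to\mu_n$ is bilinear and $\langle g,g^\ell\rangle=\lambda$. Now $nf$ is a homomorphism, so $f$ has values in $\mu_{n|G|}$, on which $\Gamma_v$ acts trivially. The invariant is therefore $\inv_v(\xi\cup u)$. It is non-zero for surjective $u$, by the formula for the tame symbol.
\end{proof}

\begin{lemma}\label{lem:conj}
Let $P\to\Gamma_\Sigma\times M$ be a surjection, where $M$ is cyclic and acts trivially on $\mu$. Let $\gamma$ be a $2$-cochain on $P$ such that $d\gamma$ is inflated from a cocycle $\omega$ cohomologous to $w\cup\pr$, with $w\in Z^2(\Gamma_\Sigma,\wh M)$. Let $g\in P$ lift $z\in M$, and let $\xi:\Gamma_v\to P$ lift $\Gamma_v\to\Gamma_\Sigma$. Then
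\[\inv_v\big((g^{-1}\xi g)^*\gamma-\xi^*\gamma\big)=\inv_v w(z).\]
\end{lemma}
\begin{proof}
Put $c_g(y)=g^{-1}yg$. The usual operator
\[(h_gf)(y_1,\dots,y_r)=\sum_{j=0}^r(-1)^jf(y_1,\dots,y_j,g,c_gy_{j+1},\dots,c_gy_r)\]
satisfies $c_g^*-1=dh_g+h_gd$ and commutes with inflation. So the cocycle in question is cohomologous to $\xi^*h_z\omega$. Since $z$ is central, $h_z$ preserves coboundaries. Finally $h_z(w\cup\pr)=w(z)$, because $w$ is normalised.
\end{proof}

\section{Harmonic analysis and primes}\label{sec:tools}

\subsection{Poisson summation}
Let $M$ be a $\Gamma_\Sigma$-module of order dividing $|G|$, with $\Sigma$ large. Put
\[c_M=\frac{|M(k)|}{|\wh M(k)|\prod_{v\in\Sigma}|M(k_v)|}.\]

\begin{lemma}\label{lem:poisson}
\hfill
\begin{enumerate}
\item Prescribe classes $u_v\in\HH^1(k_v,M)$ for $v\in\Sigma$. For $v\notin\Sigma$, prescribe classes $u_v$ modulo unramified classes, almost all zero. The number of elements of $\HH^1(k,M)$ with these localisations is
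\[c_M\sum_{x\in\HH^1(\Gamma_\Sigma,\wh M)}e\Big(\sum_v\inv_v(x\cup u_v)\Big).\]
\item If $f$ is a function on $\prod_{v\in\Sigma}Z^1(\Gamma_v,M)$ which depends only on cohomology classes, then
\[\frac1{|M|}\sum_{u\in Z^1(\Gamma_\Sigma,M)}f(u)=\frac{|M|^{-|\Sigma|}}{|\wh M(k)|}\sum_{x\in\HH^1(\Gamma_\Sigma,\wh M)}\ \sum_{(u_v)}f((u_v))\,e\Big(\sum_{v\in\Sigma}\inv_v(x\cup u_v)\Big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Poitou--Tate, the image of $\HH^1(\Gamma_\Sigma,M)$ in $\prod_{v\in\Sigma}\HH^1(k_v,M)$ is the annihilator of $\HH^1(\Gamma_\Sigma,\wh M)$. By the Greenberg--Wiles formula \cite[8.7.9]{NSW}, the kernel has order $c_M|\HH^1(\Gamma_\Sigma,\wh M)|$. This is (1) when no ramification is prescribed outside $\Sigma$. In general, enlarge $\Sigma$ and sum over the $|M(k_v)|$ unramified classes at each new place. Part (2) follows from (1) by counting coboundaries.
\end{proof}

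\subsection{Chebotarev on average}
We shall sum Frobenius traces over primes much smaller than the conductor. This is possible for most conductors, by a large sieve argument in the style of \cite{DK,LOTZ}. We include a proof because we can only afford to lose powers of $\log X$.

Fix a large set $S$, a finite Galois extension $E/k$ unramified outside $S$, an integer $D\ge2$ and $0<\varepsilon<1$. For a representation $\rho$ of $\Gamma_E$, let $\fr(\rho)$ be the product of the primes $v\notin S$ of $k$ above which $\rho$ ramifies. Put
\[\cE(\rho)=\sup_{X^\varepsilon\le Y\le X}\frac1Y\Big|\sum_{|\fp|\le Y}\tr\rho(\Frob_\fp)\Big|,\]
where $\fp$ runs over the unramified primes of $E$. Let $\cE(\fr)$ be the maximum of $\cE(\rho)$ over the non-trivial irreducible monomial $\rho$ with image of order at most $D$ and with $\fr(\rho)=\fr$. If there are none, put $\cE(\fr)=0$.

\begin{proposition}\label{prop:cheb}
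There is $0<\delta<1/2$ such that, for all $\kappa>0$,
\[\sum_{|\fr|\le X}\cE(\fr)|\fr|^{\delta-1}\ll_\kappa(\log X)^{-\kappa}.\]
\end{proposition}
\begin{proof}
We claim that there is a constant $K$ with the following property. For $1\le V\le X^{\varepsilon/20}$, at most $O((V\log X)^K)$ of these $\rho$ have $|\fr(\rho)|\le X$ and $\cE(\rho)>1/V$.

We may restrict $Y$ to a geometric progression with $O(V\log X)$ terms. So fix $Y$, and consider $J$ distinct representations for which the sum over $|\fp|\le Y$ is $\gg Y/V$. Let $\lambda_\rho$ be the completely multiplicative function which equals $\tr\rho(\Frob_\fp)$ at unramified primes of norm greater than $D^4$, and vanishes at all other primes.

The Dirichlet series of $\lambda_\rho\overline{\lambda_{\rho'}}$ is $L(s,\rho\otimes\overline{\rho'})$ times a function which is holomorphic and $\ll X^{O(1)}$ on $\operatorname{Re}s\ge3/4$. If $\rho\ne\rho'$, then Mackey's formula writes this $L$-function as a product of boundedly many non-principal Hecke $L$-functions, of conductor $X^{O(1)}$. By the convexity bound, there is $c>0$ such that
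\[\sum_\fn\lambda_\rho(\fn)\overline{\lambda_{\rho'}(\fn)}e^{-|\fn|/Z}\ll
\begin{cases}Z^{3/4}X^c,&\rho\ne\rho',\\ Z(\log Z)^c,&\rho=\rho',\end{cases}\]
the second case being a divisor bound.

Take $Z=Y^h$, where $h$ is a fixed integer with $X^c\le X^{h\varepsilon/10}$. The $h$th power of the sum over primes has the form $\sum_{|\fn|\le Z}a_\fn\lambda_\rho(\fn)$, with $a_\fn\ll1$ independent of $\rho$. The Hal\'asz--Montgomery inequality gives
\[JZ^2V^{-2h}\ll Z\big(Z(\log Z)^c+JZ^{3/4}X^c\big).\]
Since $V^{2h}X^c\le Z^{1/5}$, we get $J\ll V^{2h}(\log X)^c$. This proves the claim.

Choose $\delta\le\varepsilon/40$ with $2\delta(K+1)\le1/2$, and let $\kappa'\ge2K$. For a dyadic range $|\fr|\asymp R\ge(\log X)^{\kappa'}$, take $V=R^{2\delta}$. This range contributes
\[\ll R^{-\delta}+(R^{2\delta}\log X)^KR^{\delta-1}\ll R^{-\delta}.\]
For $|\fr|\le(\log X)^{\kappa'}$ we have $\cE(\fr)\ll\exp(-c'\sqrt{\log X})$ for some $c'>0$. This follows from the effective Chebotarev theorem \cite{LO}, together with the bounds of Stark \cite{Sta} and Siegel for an exceptional zero. Now take $\kappa'$ large.
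\end{proof}

\section{The summation formula}\label{sec:sum}

From now on $G$ is abelian-by-nilpotent, $Q=G/A$, and $\cC$ is the set of minimal classes of a filling height. Fix a large set $S$.

\subsection{The group $A$}

\begin{lemma}\label{lem:group}
Every composition factor $M$ of the $Q$-module $A$ is non-trivial, is a quotient of $A$, and satisfies $\HH^j(Q,M)=0$ for all $j$. Moreover $G\cong A\rtimes Q$, and the only normal subgroup of $G$ which surjects onto $Q$ is $G$.
\end{lemma}
\begin{proof}
For a prime $\ell$, write $Q=Q_\ell\times Q'$ with $Q_\ell$ a Sylow subgroup. The $\ell$-part of $A$ is a direct sum of $Q$-modules indexed by the simple $\mathbb F_\ell[Q']$-modules. Since $Q_\ell$ acts trivially on simple modules, the composition factors of each summand are all isomorphic. So each of them is a quotient of $A$, and none is trivial because $[G,A]=A$. Thus $M^{Q'}=0$, which gives the vanishing of cohomology and hence the splitting. A normal subgroup which surjects onto $Q$ contains $[G,A]=A$.
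\end{proof}

For $\psi:\Gamma_k\to Q$, let $\Sigma(\psi)$ consist of $S$ and the places where $\psi$ ramifies. Put
\[r(\psi)=\prod_{v\in\Sigma(\psi)\setminus S}q_v,\qquad h_M(\psi)=|\HH^1(\Gamma_{\Sigma(\psi)},\wh M)|,\]
where $\Gamma_k$ acts on the $Q$-module $M$ through $\psi$. In this section we assume the following hypothesis, which does not depend on $S$.
\begin{itemize}
\item[(T)] There is a finite Galois extension $F/k$ such that, for every composition factor $M$ of $A$, the sum of $h_M(\psi)$ over all $\psi$ with $\psi(\Gamma_F)=Q$ and $r(\psi)\le X$ is at most $X^{1+o(1)}$.
\end{itemize}

\subsection{Free extensions}
For $0\le i\le m$, put $G_i=G/K_i$ and $\Pi_i=\Gamma_S\times G_i$. Put also $\Pi=\Gamma_S\times G$. Define
\[U_i=\HH^1(\Pi/\Pi_i),\qquad R_i=\ker\big(\HH^2(\Pi/\Pi_i)\to\HH^2(A,\mu)\big).\]
These groups are finite by \eqref{eq:HS}. We have $U_0=\wh G(k)$ and $R_m=\HH^1(\Pi_m,\wh A)$.

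Choose a cochain representing each element of each $R_i$, and let $\mu_n\subset\mu$ contain all their values. Fix a finite Galois extension $E/k$, unramified outside $S$ and containing $\mu_{n|G|}$, such that all these cochains factor through $\Gal(E/k)\times G$.

Choose $g_j\in\cC\cap(K_{j-1}\setminus K_j)$ for $1\le j\le m$. Let $\langle g_{m+1}\rangle,\dots,\langle g_{m+t}\rangle$ represent the conjugacy classes of cyclic subgroups generated by elements of $\cC\cap A$. For $v\notin S$, we say that $\xi_v:\Gamma_v\to G$ has \emph{type $j$} if $v$ splits completely in $E$, the group $\xi_v(I_v)$ is conjugate to $\langle g_j\rangle$, and
\[\xi_v(\Gamma_v)=\xi_v(I_v)\quad\text{if }j\le m,\qquad\xi_v(\Gamma_v)\subseteq A\quad\text{if }j>m.\]
The types are mutually exclusive and stable under conjugation.

\begin{definition}
Fix a conjugacy class of homomorphisms $\Gamma_v\to G$ for each $v\in S$. A \emph{datum} is a family $\xi=(\xi_v:\Gamma_v\to G)_{v\in\Sigma}$, indexed by a finite set $\Sigma=\Sigma(\xi)\supseteq S$, with the following properties. For $v\in S$, the map $\xi_v$ lies in the fixed class. For $v\in\Sigma\setminus S$, the group $\xi_v(I_v)$ is generated by an element of $\cC$.

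Put $|\xi|=\prod_{v\in\Sigma\setminus S}q_v$. Let $\cD$ be the set of data with $|\xi|\le X$ which have, for every $j$, a component of type $j$ at a place of norm at least $X^\varepsilon$.

A homomorphism $\varphi:\Gamma_k\to G$ is \emph{free} (with parameters $X,\varepsilon,\eta$) if its restrictions at $S$ and at its ramified places form a datum in $\cD$, and $h_A(\varphi\bmod A)\le X^\eta$.
\end{definition}

We identify $\xi_v$ with its graph $\Gamma_v\to\Pi$, and do likewise for the fibre products which occur below. For a $2$-cocycle $\beta$, we write $\langle\beta,\xi\rangle=\sum_{v\in\Sigma}\inv_v\xi_v^*\beta$. As $\Pi\to\Pi_0$ splits, we may view $R_0$ as a subgroup of $\HH^2(\Pi,\mu)$.

\begin{theorem}[Summation formula]\label{thm:sum}
Assume \textup{(T)}. For each $0<\varepsilon<1$ there is $\eta>0$ such that, for all $\kappa>0$,
\[\frac{\#\{\varphi\text{ free}\}}{|G|}=\frac1{|\wh G(k)|}\sum_{\beta\in R_0}\sum_{\xi\in\cD}\frac{e(\langle\beta,\xi\rangle)}{|G|^{|\Sigma(\xi)|}}+O\Big(\frac X{(\log X)^\kappa}\Big).\]
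\end{theorem}

The proof takes up the rest of this section. We apply Proposition \ref{prop:cheb} with $D=|G|^{|G|+1}$, and set $\eta=\varepsilon\delta/2$.

\subsection{Intermediate sums}
An \emph{$i$-pair} $(\psi,\xi)$ consists of a datum $\xi\in\cD$ and a homomorphism $\psi:\Gamma_\Sigma\to G_i$, where $\Sigma=\Sigma(\xi)$, such that $\psi|_{\Gamma_v}=\xi_v\bmod K_i$ for all $v\in\Sigma$. Let $\gamma\in R_i$, with $d\gamma$ inflated from $\omega\in Z^3(\Pi_i)$. By Lemma \ref{lem:large} we can write $\psi^*\omega=d\vartheta$ on $\Gamma_\Sigma$. Put
\[I_\gamma(\psi,\xi)=\sum_{v\in\Sigma}\inv_v(\xi_v^*\gamma-\vartheta|_{\Gamma_v}).\]
By reciprocity, this depends neither on $\vartheta$ nor on the representative of $\gamma$. Define
\[\Phi_i=\frac1{|G_i||U_i|}\sum_{\gamma\in R_i}\ \sum_{i\text{-pairs }(\psi,\xi)}\frac{e(I_\gamma(\psi,\xi))}{|K_i|^{|\Sigma(\xi)|}}.\]
Then $\Phi_0$ is the main term of Theorem \ref{thm:sum}. We shall compare the left-hand side with $\Phi_m$, and then each $\Phi_i$ with $\Phi_{i-1}$.

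Order the finite places compatibly with their norms. For $\xi\in\cD$, the \emph{marked prime} $p_j$ is the last place of type $j$. Suppose that all components of $\xi$ other than the one at $p_j$ are fixed, and call the resulting datum $\xi'$. Then $p_j$ ranges over the places outside $\Sigma(\xi')$ which split completely in $E$ and lie in a certain interval of the ordering, with norms in $[X^\varepsilon,X/|\xi'|]$. The component at $p_j$ ranges over all homomorphisms of type $j$.

For any $i$-pair, the map $\Gamma_\Sigma\to\Pi_i$ is surjective. Indeed, the inertia groups at $p_1,\dots,p_i$ die in $\Gamma_S$ and their images generate $G_i$.

\subsection{Summing over a marked prime}\label{sec:marked}
Let $\Lambda=\Gamma_{\Sigma'}$, where $\Sigma'\supseteq S$, and let $\psi:\Lambda\to G_i$ induce a surjection $\Lambda\to\Pi_i$. Let $\Lambda_1$ be the kernel of this surjection, and put $\wt\Pi=\Lambda\times_{\Pi_i}\Pi$. Let $L$ be the compositum of $E$ and the field cut out by $\psi$, and let $\Lambda_0\supseteq\Lambda_1$ be the subgroup of $\Lambda$ fixing $L$.

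Let $\beta\in Z^2(\wt\Pi)$ have trivial class on $A$, and let $j>i$. Consider the homomorphisms $\iota:\mu_{|G|}\to G$ with image conjugate to $\langle g_j\rangle$. Put $Z=\operatorname{im}\iota$ if $j\le m$, and $Z=A$ otherwise. The class of $\beta$ on $Z$ is trivial. Hence its class on $\Lambda_0\times Z$ is the sum of a class from $\Lambda_0$ and of $x_Z\cup\pr$, for a unique $x_Z\in\Hom(\Lambda_0,\wh Z)$. On $\Lambda_1$, the map $x_Z$ is given by the commutator pairing of $\beta$. Composing $x_Z$ with $\iota$ gives a character $\chi_\iota$ of $\Lambda_0$, of order dividing $|G|$.

Let $p\notin\Sigma'$ split completely in $L$, and let $\xi_p$ be of type $j$, with restriction to inertia given by $\iota$. The class from $\Lambda_0$ is unramified at $p$, so it has invariant zero. With a suitable sign convention for $\chi_\iota$, the formula for the tame symbol gives
\begin{equation}\label{eq:tame}
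e(\inv_p\xi_p^*\beta)=\chi_\iota(\Frob_p).
\end{equation}
In particular, this is unchanged when $\xi_p$ is twisted by an unramified homomorphism $\Gamma_p\to Z$.

\begin{lemma}\label{lem:marked}
Suppose that every $\chi_\iota$ is non-trivial. Let $p$ run over the places outside $\Sigma'$ which split completely in $L$ and lie in an interval with norms in $[X^\varepsilon,Y]$, where $Y\le X$. Then
\[\sum_p\ \sum_{\xi_p\text{ of type }j}e(\inv_p\xi_p^*\beta)\ll Y\max_\rho\cE(\fr(\rho))+Y^{1/2}+|\Sigma'|,\]
where $\rho$ runs over the irreducible constituents of the representations $\Ind_{\Gamma_L}^{\Gamma_E}\chi_\iota$.
\end{lemma}
\begin{proof}
By \eqref{eq:tame}, the inner sum is $|Z|\sum_\iota\chi_\iota(\Frob_p)$. It does not depend on the choice of decomposition group at $p$, because another choice conjugates the maps $\xi_p$ by an element of $\wt\Pi$. We may therefore average over the primes of $L$ above $p$. Up to $O(Y^{1/2}+|\Sigma'|)$, this gives a bounded linear combination of sums of $\tr\rho(\Frob_\fp)$ over primes of $E$.

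Each $\rho$ is non-trivial since $\chi_\iota\ne1$. Its image has order at most $D$ and is abelian-by-nilpotent, because $\Gal(L/E)$ is nilpotent. So $\rho$ is monomial \cite[Thm.~6.23]{Isa}, and $\cE(\rho)\le\cE(\fr(\rho))$.
\end{proof}

\subsection{The abelian layer}

\begin{proposition}\label{prop:A}
We have $\#\{\varphi\text{ free}\}/|G|=\Phi_m+O(X^{1-c})$ for some $c>0$.
\end{proposition}
\begin{proof}
If $A=1$, there is nothing to prove. Otherwise, fix $\Sigma$, the marked primes, and $\psi:\Gamma_\Sigma\to Q$. The lifts of $\psi$ to $G=A\rtimes Q$ are the cocycles with values in $A$. Lemma \ref{lem:poisson}(2) gives
\[\frac{\#\{\varphi\text{ free}\}}{|G|}=\frac1{|Q||U_m|}\sum_{\substack{m\text{-pairs }(\psi,\xi)\\h_A(\psi)\le X^\eta}}|A|^{-|\Sigma|}\sum_{x\in\HH^1(\Gamma_\Sigma,\wh A)}e(\langle x\cup\pr,\xi\rangle).\]
For $j>m$, type $j$ is stable under unramified twists with values in $A$. So the classes $x$ which ramify at $p_j$ contribute zero. We may thus restrict to $x\in\HH^1(\Lambda,\wh A)$, where $\Lambda=\Gamma_{\Sigma'}$ and $\Sigma'=\Sigma\setminus\{p_j:j>m\}$. There are at most $X^{\eta+o(1)}$ such classes.

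The classes inflated from $\HH^1(\Pi_m,\wh A)=R_m$ give $\Phi_m$, except for the terms with $h_A(\psi)>X^\eta$. For such $\psi$ we have $h_M(\psi)>X^{\eta/|A|}$ for some composition factor $M$. Also $\psi(\Gamma_F)=Q$ when $X$ is large, because the marked primes are then unramified in $F$. Each $\psi$ lies in at most $X^{1+o(1)}/r(\psi)$ pairs. By (T), the missing terms are $O(X^{1-\eta/|A|+o(1)})$.

Now let $x$ be any other class, and use the notation of \S\ref{sec:marked} with $i=m$ and $\beta=x\cup\pr$. By inflation--restriction, $x(\Lambda_1)$ is a non-zero submodule of $\wh A$. The conjugates of the $g_j$ with $j>m$ generate $A$. Hence, for some $j>m$, this submodule is non-trivial on one conjugate of $g_j$, and so on all of them. For this $j$, every $\chi_\iota$ is non-trivial.

We claim that each $\rho$ in Lemma \ref{lem:marked} ramifies above one of $p_1,\dots,p_m$. Suppose not. Then $\rho$ is trivial on the closed normal subgroup $J\subseteq\Lambda$ generated by the inertia groups above these primes. So $\chi_\iota$, which is a constituent of $\rho|_{\Lambda_0}$, is trivial on $[J,\Lambda_0]$. But $J$ surjects onto $Q$, and $\wh A$ has no trivial composition factor as a $Q$-module. Therefore $x([J,\Lambda_0])=x(\Lambda_0)$, and $\chi_\iota=1$. This is a contradiction.

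It follows that $|\fr(\rho)|\ge X^\varepsilon$. We now sum over $p_j$ and $\xi_{p_j}$ first, with the other components fixed. By Lemma \ref{lem:marked} and Proposition \ref{prop:cheb}, these classes $x$ contribute
\[\ll X^{\eta+o(1)}\sum_{|\fn|\le X}\frac X{|\fn|}\Big(X^{-\varepsilon/2}+\sum_{\fr\mid\fn,\ |\fr|\ge X^\varepsilon}\cE(\fr)\Big)\ll X^{1+\eta-\varepsilon\delta+o(1)}.\qedhere\]
\end{proof}

\subsection{The central layers}

\begin{proposition}\label{prop:central}
For $1\le i\le m$ we have $\Phi_i=\Phi_{i-1}+O(X(\log X)^{-\kappa})$.
\end{proposition}
\begin{proof}
The group $M=K_{i-1}/K_i$ has prime order $\ell$ and is central in $G_i$. Sort the $i$-pairs $(\psi',\xi)$ according to the prime $p=p_i$, the set $\Sigma'=\Sigma\setminus\{p\}$, and the reduction $\psi$ of $\psi'$ to $G_{i-1}$. Then $\psi$ is trivial on $\Gamma_p$, so it factors through $\Lambda=\Gamma_{\Sigma'}$. Put
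\[\wt\Pi=\Lambda\times_{\Pi_{i-1}}\Pi,\qquad\wt\Pi_i=\Lambda\times_{\Pi_{i-1}}\Pi_i,\qquad\Lambda_1=\ker(\Lambda\to\Pi_{i-1}).\]
In both $\Phi_i$ and $\Phi_{i-1}$, we need only consider those $\psi$ which lift to $G$ at every place of $\Sigma'$. For these, the central extension $\wt\Pi_i$ of $\Lambda$ splits, by Lemma \ref{lem:large}(2). Fix an isomorphism $\wt\Pi_i\cong\Lambda\times M$.

Let $\gamma\in R_i$, and regard $\omega=d\gamma$ as a cocycle on $\wt\Pi_i$.

\emph{Step 1: the terms with $[\omega]\ne0$ in $\HH^3(\wt\Pi_i,\mu)$ sum to zero.}
Suppose first that $\omega$ has non-zero class on $M$. Let $Z=\xi_p(\Gamma_p)$. Twisting $\xi_p$ by an unramified homomorphism to $Z\cap K_i$ preserves its type and its image in $G_i$. By Lemma \ref{lem:twist} and the choice of $E$, this multiplies $e(I_\gamma)$ by a non-trivial character of the twist. So the sum vanishes.

Suppose next that $\omega$ has zero class on $M$. We have $\HH^3(\Lambda,\mu)=0$ and $\HH^2(M,\mu)=0$. The Hochschild--Serre spectral sequence then shows that $[\omega]=w\cup\pr$ for some $w\in\HH^2(\Lambda,\wh M)$. If $w\ne0$, then $w$ is non-zero at some $v\in\Sigma'$, by Lemma \ref{lem:large}(2). Conjugating $\xi_v$ by $g_i$ permutes the $i$-pairs under consideration. By Lemma \ref{lem:conj}, it multiplies $e(I_\gamma)$ by a constant different from $1$. So the sum vanishes again.

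\emph{Step 2: Poisson summation.}
Now suppose that $\omega=d\nu$, with $\nu$ a cochain on $\wt\Pi_i$. Then $\beta_\gamma=\gamma-\nu$ is a cocycle on $\wt\Pi$. Taking $\vartheta=\psi'^*\nu$ shows that $I_\gamma(\psi',\xi)=\langle\beta_\gamma,\xi\rangle$.

The lifts $\psi'$ of $\psi$ correspond to the elements of $\Hom(\Gamma_\Sigma,M)$. Applying Lemma \ref{lem:poisson}(2) to the sum over them, we obtain
\[\Phi_i=\frac1{|G_{i-1}||U_i||\wh M(k)|}\sum_{(i-1)\text{-pairs }(\psi,\xi)}|K_{i-1}|^{-|\Sigma|}\sum_{\gamma}\sum_xe(\langle\beta_\gamma+x\cup\pr,\xi\rangle).\]
Here $\gamma$ runs over the elements of $R_i$ with $[\omega]=0$, and $x$ runs over $\HH^1(\Gamma_\Sigma,\wh M)$. Unramified twists of $\xi_p$ with values in $\xi_p(\Gamma_p)$ preserve its type, and by \eqref{eq:tame} they preserve $\langle\beta_\gamma,\xi\rangle$. So the classes $x$ which ramify at $p$ contribute zero, and we may take $x\in\HH^1(\Lambda,\wh M)$.

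\emph{Step 3: regrouping.}
The long exact sequence for $C^\bullet(\Lambda)\subseteq C^\bullet(\wt\Pi_i)\subseteq C^\bullet(\wt\Pi)$, together with \eqref{eq:HS} and Lemma \ref{lem:descent}, gives
\[0\to\wh M(k)\to U_{i-1}\to U_i\to\HH^1(\Lambda,\wh M)\to\HH^2(\wt\Pi/\Lambda)\to\HH^2(\wt\Pi/\wt\Pi_i).\]
By Lemma \ref{lem:descent}, the last group contains $R_i$. Let $\wt R\subseteq\HH^2(\wt\Pi/\Lambda)$ be the preimage of $R_i$. Then
\[\wt R\cap\HH^2(\Pi/\Pi_{i-1})=R_{i-1},\qquad|\wt R|\le O(1)^{|\Sigma|}.\]

Since $\HH^3(\Lambda,\mu)=0$, each $\beta\in\wt R$ is represented by a cocycle, and $\langle\beta,\xi\rangle$ is well defined by reciprocity. For the same reason, $\gamma$ lifts to $\wt R$ if and only if $[\omega]=0$. Thus $\beta_\gamma+x\cup\pr$ runs over $\wt R$, and takes each value $|U_i||\wh M(k)|/|U_{i-1}|$ times. Therefore
\[\Phi_i=\frac1{|G_{i-1}||U_{i-1}|}\sum_{(i-1)\text{-pairs }(\psi,\xi)}|K_{i-1}|^{-|\Sigma|}\sum_{\beta\in\wt R}e(\langle\beta,\xi\rangle).\]
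For $\beta\in R_{i-1}$ we have $\langle\beta,\xi\rangle=I_\beta(\psi,\xi)$. These terms give exactly $\Phi_{i-1}$.

\emph{Step 4: the remaining classes.}
Let $\beta\in\wt R\setminus R_{i-1}$. By Lemma \ref{lem:descent}, its commutator pairing is non-trivial on $\Lambda_1\times K_{i-1}$ and trivial on $\Lambda_1\times K_i$. Every conjugate of $g_i$ generates $M$. Hence all the characters $\chi_\iota$ attached to $\beta$ and type $i$ are non-trivial.

The group $\wt R$ depends only on $\Sigma'$ and $\psi$, so we may sum over $p$ and $\xi_p$ first. For a given $\Sigma'$, there are at most $O(1)^{|\Sigma'|}$ choices for $\psi$, $\beta$ and the other components of $\xi$. Let $d(\fn)$ be the number of divisors of $\fn$. Lemma \ref{lem:marked} gives
\begin{align*}
\Phi_i-\Phi_{i-1}&\ll\sum_{|\fn|\le X}d(\fn)^{O(1)}\frac X{|\fn|}\Big(X^{-\varepsilon/2}+\sum_{\fr\mid\fn}\cE(\fr)\Big)\\
&\ll X(\log X)^{O(1)}\Big(X^{-\varepsilon/2}+\sum_{|\fr|\le X}\cE(\fr)|\fr|^{\delta-1}\Big).
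\end{align*}
Proposition \ref{prop:cheb} completes the proof.
\end{proof}

Theorem \ref{thm:sum} follows from Propositions \ref{prop:A} and \ref{prop:central}.

\section{Torsion in class groups}\label{sec:torsion}

We use the following consequence of \cite[Lem.~2.6]{LS}. For every thin set $\Omega$, there is a finite Galois extension $F/k$ such that
\begin{equation}\label{eq:thin}
\varphi(\Gamma_F)\ne G\quad\text{for all }\varphi\in\Omega.
\end{equation}

\begin{proposition}\label{prop:T}
Each of the conditions \textup{(a)}, \textup{(b)}, \textup{(c)} of Theorem \ref{thm:local} implies \textup{(T)}.
\end{proposition}
\begin{proof}
In case (a) there is nothing to prove. In case (b), a surjective $\psi$ acts on $M$ through a quadratic extension $K/k$. By Lemma \ref{lem:poisson}(1), $h_M(\psi)\le X^{o(1)}|\Cl(K)[3]|$. Each $K$ arises from at most $X^{1+o(1)}/|\Delta_{K/k}|$ of the $\psi$. The average of $|\Cl(K)[3]|$ is bounded by \cite{DW}, and (T) follows.

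Now assume (c), and choose $F$ for $\Omega_0$ as in \eqref{eq:thin}. By Lemma \ref{lem:group}, we can write a given composition factor as $M=A/A'$. Choose homomorphisms $\iota_1,\dots,\iota_s:\mu_{|G|}\to A'$, with non-trivial images which generate $A'$. We allow $s=0$. Let $Y=X^C$, where $C$ is a sufficiently large constant.

Fix $\psi$ with $\psi(\Gamma_F)=Q$ and $r(\psi)\le X$, and put $\Sigma=\Sigma(\psi)$. Let $L$ be obtained by adjoining $\mu_{|G|}$ to the field cut out by $\psi$. We shall construct many surjective lifts of $\psi$.

\emph{Prescribing ramification.}
For a prime $\mathfrak P$ of $L$ above $v\notin\Sigma$, the map $\iota_j$ defines a class in $\HH^1(L_{\mathfrak P},A')$ modulo unramified classes. Corestrict it to $k_v$, and extend this construction additively to ideals. Each tuple $(\fn_1,\dots,\fn_s)$ of ideals of $L$ prime to $\Sigma$ then prescribes $A'$-valued ramification outside $\Sigma$, with $\iota_j$ used for $\fn_j$. We consider the tuples with all $|\fn_j|\le Y$.

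Let $V=A$ or $A'$. A class $x\in\HH^1(\Gamma_\Sigma,\wh V)$ pairs with this ramification to give $\prod_j\chi_{x,j}(\fn_j)$, where $\chi_{x,j}$ is the Hecke character of $L$ obtained from $x|_{\Gamma_L}$ and $\iota_j$. Let $\mathcal X_V$ be the group of those $x$ for which all the $\chi_{x,j}$ are trivial. By the convexity bound, there is $c>0$ such that
\[\sum_{\fn_1,\dots,\fn_s}\prod_j\chi_{x,j}(\fn_j)=\mathbf 1_{\mathcal X_V}(x)(\varrho Y)^s+O(X^{O(1)}Y^{s-c}).\]
Here $\varrho$ is the density of the ideals of $L$ prime to $\Sigma$. We have $\varrho=X^{o(1)}$ by the Brauer--Siegel theorem, and $c_V=X^{o(1)}$. The usual bound for class numbers gives $|\HH^1(\Gamma_\Sigma,\wh V)|\le X^{O(1)}$. So the error terms remain negligible after summing over $x$, provided that $C$ is large.

\emph{Counting classes.}
Consider the pairs formed by a tuple and a class $u\in\HH^1(k,A)$ which is trivial on $\Sigma$ and has the ramification prescribed by the tuple. By Lemma \ref{lem:poisson}(1), there are $|\mathcal X_A|Y^sX^{o(1)}$ such pairs. The map $\HH^1(\Gamma_\Sigma,\wh M)\to\HH^1(\Gamma_\Sigma,\wh A)$ has bounded kernel and lands in $\mathcal X_A$. Hence $|\mathcal X_A|\gg h_M(\psi)$.

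We discard two kinds of pairs. The first are those for which $u$ maps to zero in $\HH^1(k,M)$. Such a $u$ comes from a class in $\HH^1(k,A')$ with the same ramification outside $\Sigma$, and with one of $X^{o(1)}$ possible localisations on $\Sigma$. The group $\mathcal X_{A'}=\HH^1(\Gal(L/k),\wh{A'})$ has bounded order. By Lemma \ref{lem:poisson}(1), there are at most $Y^sX^{o(1)}$ of these pairs.

The second are those for which, for some $j$, no prime below $\fn_j$ divides $\mathrm N_{L/k}(\fn_1\cdots\fn_s)$ exactly once. There are at most $Y^{s-1/2+o(1)}$ such tuples, each lying in at most $X^{O(1)}$ pairs. So the number $P(\psi)$ of remaining pairs satisfies
\begin{equation}\label{eq:pairs}
h_M(\psi)\le X^{o(1)}\big(1+P(\psi)Y^{-s}\big).
\end{equation}

\emph{Comparison with \textup{(c)}.}
Choose a cocycle in each class $u$. Each remaining pair then gives a lift $\varphi:\Gamma_k\to A\rtimes Q$ of $\psi$. The image of $\varphi$ surjects onto $Q$ and contains a conjugate of each $\operatorname{im}\iota_j$, so it contains $A'$. Modulo $A'$, it cannot be a complement to $M$, because $\HH^1(Q,M)=0$ and $u$ is non-zero in $\HH^1(k,M)$. So $\varphi$ is surjective. Lemma \ref{lem:group} now gives $\varphi(\Gamma_F)=G$, whence $\varphi\notin\Omega_0$.

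Let $R$ be the product of the norms of the primes outside $\Sigma$ at which $\varphi$ ramifies. These primes divide $\mathrm N_{L/k}(\fn_1\cdots\fn_s)$, and the part of this ideal prime to them is squarefull. So $\varphi$ arises from at most $(Y^s/R)^{1/2}X^{o(1)}$ pairs. Moreover $H_0(\varphi)\ll XR$. Summing over dyadic ranges of $R$ and using (c), we get
\[\sum_\psi P(\psi)\le X^{o(1)}\max_{1\le R\le Y^s}XR\,(Y^s/R)^{1/2}=X^{1+o(1)}Y^s.\]
There are at most $X^{1+o(1)}$ choices for $\psi$, so \eqref{eq:pairs} yields (T).
\end{proof}

\section{The leading constant}\label{sec:constant}

\subsection{The main term}
The group $\bar k^\times$ is uniquely divisible modulo torsion, and $\Br BG/\Br k$ is killed by $|G|$. Hence
\[\Br BG/\Br k=\HH^2\big((\Gamma_k\times G)/\Gamma_k\big).\]
By Lemma \ref{lem:descent}, this group contains $R_0$, and $\langle\beta,\xi\rangle$ is the Brauer--Manin pairing. The group $\Br_\cC BG/\Br k$ is finite \cite[Cor.~6.30]{LS}. Its elements vanish in $\HH^2(A,\mu)$ by \cite[Lem.~6.38(1)]{LS}, because $\cC\cap A$ generates $A$. So we may take $S$ large enough that $R_0$ contains $\Br_\cC BG/\Br k$, and that every place outside $S$ is good for $H$.

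Let $W_S\subseteq BG[\Adele_k]_\cC$ be the set of adelic points which lie in the fixed classes at $S$ and in $BG(\mathcal O_v)_\cC$ elsewhere. Let $H_S$ be the product of the local heights of the fixed classes. If $\varphi\in W_S$ has datum $\xi$, then $H(\varphi)^a=H_S^a|\xi|$. We therefore put $X=(B/H_S)^a$.

\begin{theorem}\label{thm:free}
Assume \textup{(T)}. There is $c>0$ such that, for fixed $\varepsilon$ and $B\to\infty$,
\[\frac{\#\{\varphi\text{ free}\}}{|G|\,B^a(\log B)^{b-1}}=c(k,G,H)\,\frac{\tau_H(W_S\cap BG(\Adele_k)_\cC^{\Br})}{\tau_H(BG(\Adele_k)_\cC^{\Br})}+O(\varepsilon^c)+o(1).\]
Neither $c$ nor the constant implied in $O(\varepsilon^c)$ depends on $\varepsilon$.
\end{theorem}
\begin{proof}
For $v\notin S$ and $\beta\in R_0$, put $b_v(\beta)=|G|^{-1}\sum e(\inv_v\xi_v^*\beta)$, where the sum is over the $\xi_v$ with ramification type in $\cC$. By the mass formula \cite[Cor.~8.11]{LS}, $b_v(0)$ has mean value $b$.

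The homomorphisms of type $j$ contribute at least $1/|G|$ to $b_v(0)$ whenever $v$ splits completely in $E$. Put $c=1/(|G|[E:k])$. The standard upper bound for sums of multiplicative functions \cite[Thm.~01]{HT} gives
\[\sum_{|\xi|\le X,\ \xi\notin\cD}|G|^{-|\Sigma(\xi)|}\ll\varepsilon^cX(\log X)^{b-1}.\]
So in Theorem \ref{thm:sum} we may sum over all data with $|\xi|\le X$.

The term for $\beta$ is then governed by $\prod_{v\notin S}(1+b_v(\beta)q_v^{-s})$. By \cite[Thm.~8.23]{LS}, this is a product of Hecke $L$-functions times an Euler product which converges absolutely for $\operatorname{Re}s>1/2$. There is one $L$-function for each Galois orbit in $\cC$ along which the residue of $\beta$ is algebraic, and its character is that residue. Hence the pole at $s=1$ has order less than $b$ unless $\beta\in\Br_\cC BG$. By a contour shift, the classes outside $\Br_\cC BG$ contribute $o(X(\log X)^{b-1})$.

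If $\beta\in\Br_\cC BG$, then $b_v(\beta)=b_v(0)$ for all $v\notin S$. By orthogonality, the sum over these $\beta$ is zero unless $W_S\subseteq BG(\Adele_k)_\cC^{\Br}$. In the latter case it is asymptotic to
\[\frac{|\Br_\cC BG/\Br k|}{|\wh G(k)|}\prod_{v\in S}\frac1{|\mathrm{Aut}\,\xi_v|}\cdot\lim_{s\to1^+}(s-1)^b\prod_{v\notin S}\Big(1+\frac{b_v(0)}{q_v^s}\Big)\cdot\frac{X(\log X)^{b-1}}{(b-1)!}.\]
By the definition of the Tamagawa measure, the product over $S$ times the limit equals $H_S^a\tau_H(W_S)$. Substituting $X=(B/H_S)^a$ and comparing with \eqref{eq:LS} gives the result.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Hypothesis (T) holds by Proposition \ref{prop:T}. An open set $W$ is an increasing union of finite disjoint unions of sets $W_S$, with $S$ as large as we like. So we may assume that $W=W_S$.

A free $\varphi$ lies in $W_S$ and has height at most $B$. The images of the inertia groups above its marked primes generate $G$, and these primes have norm at least $X^\varepsilon$. By \eqref{eq:thin}, it follows that $\varphi\notin\Omega$ once $B$ is large. Now apply Theorem \ref{thm:free} and let $\varepsilon\to0$.
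\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (2) fails, then condition (c) of Theorem \ref{thm:local} holds, which gives (1). In case (1), the bound for the Dirichlet series follows by partial summation. In case (2), the upper limit is infinite and the series diverges for $s<\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
The hypothesis implies (c), so Theorem \ref{thm:local} gives the asymptotic formula. For a continuity set $W$, apply Theorem \ref{thm:local} to the interiors of $W$ and of its complement. The two lower bounds add up to the total count, so both are sharp.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A Heisenberg group}
Let $G$ be the Heisenberg group over $\mathbb F_4$, in its regular representation, and let $k=\Q$. The minimal classes for the discriminant are those of the involutions. The group $G$ is the product of two elementary abelian normal subgroups, so the discriminant is filling. Miller and Santens \cite[Conj.~1.1]{MS} make \eqref{eq:LS} explicit in this case. Theorem \ref{thm:local}(a) proves the lower bound in this case of the conjecture.

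\begin{proof}[Proof of Corollary \ref{cor:trans}]
For this $G$ and $\cC$, the group $\Br_\cC BG/\Br\Q$ has order $4$ and its algebraic part is trivial \cite[Thm.~1.3, \S2.1]{MS}. By \cite[Lem.~8.21]{LS}, the constant $c(\Q,G,H)$ is a sum of four Euler products, one for each Brauer class. The algebraic variant retains only the product for the trivial class.

Take $S$ large, and modify the discriminant at the places of $S$ by giving very large local height to every non-trivial homomorphism. The four Euler products then have ratios as close to $1$ as we like. By Theorem \ref{thm:local}(a), the count is eventually more than three times the algebraic prediction, whichever thin set is removed.
\end{proof}

The same argument applies to anticanonical heights on Saltman's $p$-groups \cite{Sal}, over a sufficiently large number field.

\subsection{$A_4$-quartics}
The discriminant of an $A_4$-quartic is the square of an anticanonical height. Theorem \ref{thm:main} therefore gives
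\[\limsup_{B\to\infty}\frac{2\,\#\{A_4\text{-quartic fields }K/\Q:|\Delta_K|\le B\}}{B^{1/2}\log B}\ge c(\Q,A_4,\Delta),\]
where fields are counted up to isomorphism. Thus the constant in \cite[Conj.~1.1]{LS} cannot be replaced by anything smaller than the value \eqref{eq:LS}.

\subsection{Dihedral groups}\label{sec:dihedral}
Theorem \ref{thm:main} applies to every dihedral group, and to every group of squarefree order. For dihedral groups of order $2^u3^v$, Theorem \ref{thm:local}(b) gives the bound for the lower limit, with arbitrary local conditions.

Let $G$ be dihedral of order $2\ell$, where $\ell$ is an odd prime, and let $k=\Q$, so that $b=2$. An unramified cyclic extension of degree $\ell$ of a quadratic field gives a $G$-extension which is not free. By Theorem \ref{thm:free}, the upper bound assumed in Corollary \ref{cor:equi} would therefore imply
\[\sum_{[K:\Q]=2,\ |\Delta_K|\le X}|\Cl(K)[\ell]|=o(X\log X).\]
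This is open for general $\ell$.

\begin{thebibliography}{99}
\bibitem{AB} B. Alberts, A. Bucur, \emph{Counting number fields using multiple Dirichlet series}, arXiv:2602.23619.
\bibitem{ALOWW} B. Alberts, R. Lemke Oliver, J. Wang, M. M. Wood, \emph{Inductive methods for counting number fields}, preprint, 2025.
\bibitem{AO} B. Alberts, E. O'Dorney, \emph{Harmonic analysis and statistics of the first Galois cohomology group}, Res. Math. Sci. 8 (2021).
\bibitem{DW} B. Datskovsky, D. Wright, \emph{Density of discriminants of cubic extensions}, J. reine angew. Math. 386 (1988).
\bibitem{Dem} J. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.
\bibitem{DK} W. Duke, E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem{FLN} C. Frei, D. Loughran, R. Newton, \emph{The Hasse norm principle for abelian extensions}, Amer. J. Math. 140 (2018).
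\bibitem{HT} R. Hall, G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem{Har} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994).
\bibitem{HW} Y. Harpaz, O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020).
\bibitem{Isa} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.
\bibitem{Kim} M. Kim, \emph{Arithmetic Chern--Simons theory I}, arXiv:1510.05818.
\bibitem{KW} J. Kl\"uners, J. Wang, \emph{$\ell$-torsion bounds for the class group of number fields with an $\ell$-group as Galois group}, arXiv:2003.12161.
\bibitem{KP} P. Koymans, C. Pagano, \emph{On Malle's conjecture for nilpotent groups, I}, arXiv:2103.17223.
\bibitem{KP2} P. Koymans, C. Pagano, \emph{Malle's conjecture for fair counting functions}, arXiv:2309.04838.
\bibitem{LO} J. Lagarias, A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977.
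\bibitem{LL} A. Landesman, I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem{LOTZ} R. Lemke Oliver, J. Thorner, A. Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. 235 (2024).
\bibitem{LP} D. Loughran, R. Paterson, \emph{Lower bounds for counting $A_4$-quartic fields}, preprint, 2025.
\bibitem{LS} D. Loughran, T. Santens, \emph{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.
\bibitem{LS26} D. Loughran, T. Santens, \emph{The leading constant in Malle's conjecture}, arXiv:2606.04983.
\bibitem{Mal} G. Malle, \emph{On the distribution of Galois groups, II}, Experiment. Math. 13 (2004).
\bibitem{MS} J. B. Miller, T. Santens, \emph{A refined Malle conjecture for Heisenberg groups}, arXiv:2607.06476.
\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
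\bibitem{Pey} E. Peyre, \emph{Libert\'e et accumulation}, Doc. Math. 22 (2017).
\bibitem{Sal} D. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).
\bibitem{San} T. Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.
\bibitem{Ser} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.
\bibitem{ST} A. Shankar, F. Thorne, \emph{On the asymptotics of cubic fields ordered by general invariants}, preprint, 2022.
\bibitem{SV} A. Shankar, I. Varma, \emph{Malle's conjecture for Galois octic fields over $\Q$}, preprint, 2025.
\bibitem{Sta} H. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).
\bibitem{Tav} J. Tavernier, \emph{Counting abelian number fields with restricted ramification type}, arXiv:2507.00448.
\bibitem{Woo} M. M. Wood, \emph{On the probabilities of local behaviors in abelian field extensions}, Compos. Math. 146 (2010).
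\bibitem{Wri} D. Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. 58 (1989).
\end{thebibliography}

\end{document}
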